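\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\bs}{\mathbf s}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\add}{\mathrel{+}=}

\title{Non-computability that survives every small smooth perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fresh noise at every step makes the long-term statistics of a dynamical system on a compact domain computable. Braverman, Grigo and Rojas, who proved this, conjectured more broadly that non-computability is never robust in finite dimension.

We show that the conjecture fails for perturbations of the map itself. We construct a non-empty $C^r$-open set of self-maps of a finite-dimensional cube, each of which runs a universal computer on open sets of initial conditions. The perturbations need not respect any symmetry or other structure. For each of these maps, the probability that a random initial condition converges to a certain hyperbolic sink encodes the Halting Problem. This probability is non-computable for every rational polynomial map in the set. For a randomly perturbed map it is almost surely non-computable, even with an oracle for the perturbation. The proof is an error-correction scheme: the system simulates a smaller copy of itself, in which its own errors cancel to first order.
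\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and statement of the results}

A smooth map of a compact domain can simulate a Turing machine \cite{Moo91}, and its long-term behavior can then be non-computable. The standard simulations store the tape in ever finer digits of the state. They rely on exact relations: the operation that reads a symbol must undo, to infinite precision, the operation that wrote it. No physical device satisfies such relations.

This has led to a widely held belief that non-computability is an artifact of exactness. It appears in Moore's work \cite{Moo98}, and as the folklore principle that robustness implies decidability on bounded domains \cite{BC08}. Braverman, Grigo and Rojas \cite[Conjecture 2]{BGR12} conjectured that no non-computable phenomenon in finite dimension is robust.

A system can be perturbed in two ways. One can add fresh noise at every step. The system then has finite memory, and its invariant measures become computable \cite{BGR12}. Or one can replace the map by a nearby map, as happens when a device is not built exactly to specification. The second is the usual meaning in dynamics, where a property is robust if it holds on an open set of maps. We show that in this sense universal computation can be robust.

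Fix a two-counter machine for which the set $H$ of halting inputs is r.e.-complete.

\medskip
\noindent\textbf{Theorem A.} {\em There are integers $d,r$, a cube $X\subset\R^d$, a ball $B\subset X$ and an open set $\cU\subset C^r(X,X)$, containing a $C^\infty$ diffeomorphism, with the following property. Every $f\in\cU$ contracts $B$ to a hyperbolic sink. If $W_f$ is the basin of this sink, then an algorithm with an oracle for $f$ computes balls $V_0,V_1,\dots$ such that
\[
V_n\subset W_f\ \text{ if } n\in H,\qquad V_n\cap W_f=\emptyset\ \text{ if } n\notin H .
\]}

The orbits of $V_n$ carry out the computation on input $n$, for as long as it lasts. One neighborhood $\cU$ serves all inputs and all running times.

Since the computation takes place on sets of positive volume, it is visible in the statistics. Normalize the volume so that $\vol(X)=1$. A \emph{limiting distribution} of $f$ is a weak limit point of $\frac1n\sum_{j<n}f^j_*\vol$.

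\medskip
\noindent\textbf{Theorem B.} {\em For every $f\in\cU$, the Halting Problem is computable from $f$ and $\vol(W_f)$. It is also computable from $f$ and any limiting distribution of $f$. Hence, if $f\in\cU$ is computable, then $\vol(W_f)$ and all limiting distributions are non-computable. This applies to the polynomial maps with rational coefficients, which are dense in $\cU$.}
\medskip

Random perturbations do not help either, if they are drawn once and then frozen.

\medskip
\noindent\textbf{Theorem C.} {\em Let $(f_\omega)_{\omega\in[0,1]^m}$ be a computable family of maps in $\cU$. For Lebesgue almost every $\omega$, neither $\vol(W_{f_\omega})$ nor any limiting distribution of $f_\omega$ is computable, even with an oracle for $\omega$.}
\medskip

For example, there is a polynomial map of a cube whose statistics remain almost surely non-computable after all its coefficients are perturbed at random.

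\subsection{Comparison with previous work}

The closest result is due to Gra\c ca and Zhong \cite{GZ24}, who construct robustly non-computable basins in Euclidean space. Their configurations are points of an unbounded integer lattice, so errors can be rounded away at each step. On compact planar domains they prove computability for structurally stable systems, and they point to compactness as a decisive factor. On a compact domain rounding preserves only finitely many states, and a different mechanism is needed.

Non-computable invariant and physical measures were constructed in \cite{GHR11,RY20}, for specially chosen maps. In the logistic family, Turing-complete parameters exist but have measure zero \cite{RY26}. Hirota \cite{Hir26} obtains non-computable basin volumes within the class of replicator equations. The short deduction of Theorem B from Theorem A uses the same volume argument as that paper.

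Our proof borrows several ideas.
\begin{itemize}
\item Reliability through a hierarchy of self-simulations is due to G\'acs \cite{Gac86}; see also \cite{DRS12}.
\item Cancelling systematic errors to first order, without exact inverses, is familiar from quantum control and compilation \cite{SCHL16,BG21}.
\item The production of prescribed maps as renormalized iterates appears in Turaev's work on universal dynamics \cite{Tur15}.
\item We build maps out of shears following Ben-Or and Cleve \cite{BC92} and Anders\'en and Lempert \cite{And90,AL92}.
\end{itemize}
Two difficulties are specific to our setting. Averaging over a compact group cannot cancel errors that change volume. Moreover, there is no external controller, so the mechanism that sequences the corrections is itself perturbed.

\subsection{Discussion}

The theorems of \cite{BGR12,BRS15} on fresh noise are unaffected. Together with ours, they show that imprecision alone does not limit the memory of a compact system. It matters whether the error is renewed at each step.

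The balls $V_n$ depend on $f$. Our result therefore does not address the conjecture of Cotler and Rezchikov \cite{CR24}, whose encoders have no oracle for the map. The numbers $d$ and $r$ are large, and we have not optimized them. The proof says nothing about $C^1$ perturbations or low dimensions. It uses only the restriction of $f$ to finitely many boxes and a ball, so it also gives open sets of diffeomorphisms of any closed $d$-manifold.

\section{Preliminaries}

\subsection{Computability}

We use the standard notions of computable analysis, as in \cite{BGR12}. An oracle for $f$ supplies uniform approximations of $f$. An oracle for a measure supplies the integrals of computable continuous functions. If a bound on the $C^r$ norm of $f$ is known, then its derivatives of order less than $r$ are computable from $f$ by finite differences.

In one step, the two-counter machine tests both counters for zero, changes state, and changes each counter by at most one. The set $H$ consists of the $n$ for which it reaches its halting state from the counters $(n,0)$. A machine with r.e.-complete $H$ exists by \cite{Min67}.

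\subsection{Constants, words and first-order errors}

The construction depends on integers $r,k,K,A,N_0,q$, chosen in this order. It also depends on a triple $\bs=(s_0,s_1,s_2)$ of positive reals, chosen last. Put
\[
s=s_0,\qquad \sigma=s^A,\qquad N=N_0\,q!\,.
\]
The triple is \emph{admissible} if $s$ is sufficiently close to $0$ and $s_i^{1.27}\le s_{i+1}\le s_i^{1.25}$ for $i=0,1$.

Constants in $O(\cdot)$ may depend on all the integers, but not on $\bs$. A set is \emph{bounded} if its radius is $O(1)$. In contrast, the letter $C$ denotes \emph{absolute} constants, independent of all the integers. Its value increases finitely many times, and we take $r\ge10C+2000$ for the final value.

A quantity is \emph{small} if it is $O(\sigma^{r-C})$, and \emph{negligible} if it is $O(\sigma^{2r-C})$. We write $\approx$ for equality up to negligible terms.

A \emph{word} is a finite sequence $g_1,\dots,g_m$ of holomorphic maps with specified domains, whose length does not depend on $\bs$. We use the same symbol for a word and its composition $g_m\cdots g_1$. The word is \emph{stable} on $\Omega\subset\mathbb C^d$ if every partial composition $g_j\cdots g_i$ is defined, with derivative $O(\sigma^{-C})$, on the $\sigma^C$-neighborhood of $g_{i-1}\cdots g_1(\Omega)$.

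\begin{lemma}\label{first}
Let $w=g_m\cdots g_1$ be stable on $\Omega$.
\begin{enumerate}
\item[(a)] If each $g_j$ is replaced by $g_j+e_j$, with $e_j$ holomorphic and small, then the composition is
\[
\approx w+\sum_j D(g_m\cdots g_{j+1})\,e_j ,
\]
where the sum is evaluated along the unperturbed orbit.
\item[(b)] If each $g_j$ is replaced by a word that is stable and $\approx g_j$ on the corresponding neighborhood, then the resulting word is stable and $\approx w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta_j(x,v_1,\dots,v_j)$ be the point reached when $v_i$ is added after the $i$-th step. By telescoping, $\Theta_j$ is defined for $|v_i|\le\sigma^{C}$, with a larger $C$, and differs from the unperturbed point by $O(\sigma^{-C}\max|v_i|)$. Cauchy's estimates bound its second derivatives in $v$ by $O(\sigma^{-C})$. Taylor's formula gives (a).

In (b), a partial composition consists of the end of one subword, some complete subwords, and the beginning of another. Apply (a) and Cauchy's estimates to the middle part.
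\end{proof}

Thus $C$ grows with the \emph{depth} of substitution, but not with the length of the words. The depth below is bounded by an absolute constant.

A \emph{loop} is a word whose composition is the identity. A perturbed stable loop is $\approx\id+e$, and we call the vector field $e$ its \emph{error}. Errors add when loops are concatenated. Exact conjugation by $\psi$ replaces $e$ by $\psi^*e=(D\psi)^{-1}e\circ\psi$.

\section{Proof of Theorem A}

\subsection{Outline of the proof}

Suppose first that we may compose a few elementary maps, called gates, in any order, and that each gate makes the same error every time. We show that suitable words then reproduce the ideal gates with essentially squared errors (Section \ref{sec:correct}).

A single map can execute a word by passing through a sequence of boxes, one for each instruction. But different boxes have different errors. We require the main part of the error to depend on the address of the box in a simple way. Averaging over suitable sets of addresses then makes it the same at every occurrence of a gate (Section \ref{sec:run}).

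The word that our machine executes simulates the machine itself (Section \ref{sec:self}). In the simulated copy, the main part of the old error has cancelled. The rest of the old error produces a new main part, and this automatically has the required dependence on addresses. So the process can be iterated, and the errors tend to zero doubly exponentially (Section \ref{sec:renorm}).

Finally, an orbit performs one step of the counter machine at each level and then descends to the next level. If the counter machine halts, the orbit climbs back and falls into the sink (Section \ref{sec:compute}).

\subsection{Gates}

Let $d$ be large and even. The \emph{gates} are the following maps and their inverses, for all choices of distinct coordinates:
\[
\begin{array}{lll}
\tau_i:\ x_i\add1, & \tau_i':\ x_i\add 1/N, & \Lambda_{i,m}:\ x_i\mapsto s_mx_i\quad(m=0,1,2),\\[2pt]
E_{ij}:\ x_i\add x_j,\quad & Q_{ijm}:\ x_i\add x_jx_m,\quad & Y_{ij}:\ x_i\mapsto x_ie^{\kappa x_j}.
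\end{array}
\]
Here $\kappa$ will be $\sigma^{50}$, $\sigma^{51}$ or $\sigma^{53}$. We call the $\Lambda_{i,m}$ \emph{levers}. Gates are used only where both input and output are bounded.

\begin{lemma}\label{shear}
Let $P$ be a polynomial in at most $d-3$ coordinates other than $x_i$. Suppose it is given by a formula of depth $h$ over these coordinates and $1,1/N,s_0,s_1,s_2$. Then $x_i\add P$ is a word of length $O(4^h)$, stable on bounded sets. It involves only $x_i$, the variables of $P$, and any two further coordinates.
\end{lemma}

\begin{proof}
Let $x_\alpha,x_\beta,x_\gamma$ be $x_i$ and the two further coordinates, in any order. Following \cite{BC92}, we construct $x_\alpha\add Px_\beta$ by induction on the formula. Sums are concatenations, and signs come from inverse words. For a product, take the commutator of $x_\alpha\add P_1x_\gamma$ and $x_\gamma\add P_2x_\beta$.

At the leaves, a variable needs a gate $Q$, and $1$ needs a gate $E$. For $1/N$ take a commutator of $Q$ with $\tau'$. For $s_m$, contract $x_\beta$, apply $E$, and expand $x_\beta$. A last commutator with $\tau_\beta$ gives $x_i\add P$.

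Apart from a lever at each end, every partial composition is a polynomial map with bounded coefficients. So the word is stable.
\end{proof}

In the next two lemmas $N_0$ is assumed sufficiently divisible. They will be used finitely many times, with data independent of $N_0$ and $q$.

\begin{lemma}\label{near}
Let $b$ be a polynomial vector field with coefficients in $\mathbb Q[s]$, and let $n\ge1$. There is a word, stable on bounded sets, equal to $x+\kappa s\,b(x)+O(s^n)$.
\end{lemma}

\begin{proof}
Every divergence-free polynomial field is a linear combination of fields $\lambda(x)^mv$, where $\lambda$ is a linear form and $\lambda(v)=0$ \cite{And90}. By Zariski density, rational $\lambda$ and $v$ suffice. Such fields are multiples of $SL_d(\mathbb Z)$-conjugates of $x_2^m\partial_1$. The field $x_3^mx_1\partial_1$ has divergence $x_3^m$, and powers of rational linear forms span all polynomials. Hence the conjugates of these two kinds of fields span all polynomial fields.

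For $c\in\mathbb Q$ and $j\ge1$, the map $x_1\add c\kappa s^jx_2^m$ is a word by Lemma \ref{shear}. So is $x_1\mapsto x_1\exp(c\kappa s^jx_3^m)$, a commutator of $Y_{12}$ with $x_2\add cs^jx_3^m$. Thus, for any rational polynomial field $V$, some word equals $\id+\kappa s^jV+O(\kappa s^{j+1})$. All these maps are power series in $s$ with rational polynomial coefficients. Correct one power of $s$ at a time.
\end{proof}

The next lemma says that \emph{any} linear operation on an error can be performed by adding conjugates of it. This includes changing its sign. Let $J_Ke$ be the Taylor polynomial of $e$ at $0$ of degree less than $K$.

\begin{lemma}\label{frames}
Let $2\le K<A$. Let $T$ be a linear map, defined over $\mathbb Q$, from polynomial fields of degree less than $K$ to polynomial fields. There are finitely many words $\psi_i$, mapping bounded sets into a ball of radius $O(s)$, such that
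\[
\sum_i\psi_i^*e=T(J_Ke)+O(\sigma^r)\sup|e|
\]
on bounded sets, for every field $e$ holomorphic on the unit polydisc. The $\psi_i$ are stable on bounded sets, and their inverse words are stable on the images.
\end{lemma}

\begin{proof}
Put $\theta=\kappa s^{A-K}$, a power of $s$. Let $\Sigma$ be the group of diagonal sign matrices of determinant one. Then $\sum_{\gamma\in\Sigma}\gamma_i=0$ and $\sum_{\gamma\in\Sigma}\gamma_i\gamma_j=|\Sigma|\delta_{ij}$. For $\nu\in\{0,\dots,n\}^d$ and $\gamma\in\Sigma$ we take
\[
\psi_{\nu,\gamma}(x)=s\nu+\theta s^K\gamma\bigl(x+\theta b_{\nu,\gamma}(x)\bigr),
\qquad b_{\nu,\gamma}=\sum_i\gamma_i\,b_{\nu,i},
\]
with polynomial fields $b_{\nu,i}$ over $\mathbb Q[s]$ to be determined.

Terms of $e$ of degree at least $n$ contribute $O(s^{n-K}/\theta)\sup|e|$. Choose $n\ge K$ so that this is $O(\sigma^r)\sup|e|$, and discard them. Write $e(x)=\hat e(x/s)$. Then
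\[
s^K\psi_{\nu,\gamma}^*e=\theta^{-1}(I+\theta Db_{\nu,\gamma})^{-1}\gamma\,
\hat e\bigl(\nu+\theta s^{K-1}\gamma(x+\theta b_{\nu,\gamma})\bigr).
\]
The terms $\theta^{-1}\gamma\hat e(\nu)$ cancel in the sum over $\gamma$, and so
\begin{equation}\label{eq:frames}
s^K\sum_{\nu,\gamma}\psi_{\nu,\gamma}^*e=-|\Sigma|\sum_{\nu,i}\hat e_i(\nu)\,\partial_ib_{\nu,i}+s\,R .
\end{equation}
Here $R$ is a power series in $s$. Its coefficients are linear in $\hat e$, and are rational polynomials in $x$, the $b_{\nu,i}$ and their derivatives.

The values $\hat e_i(\nu)$ determine $\hat e$, and $\partial_ib_{\nu,i}$ can be any polynomial field. So the first term on the right can be any linear map from $\hat e$ to polynomial fields. The target $s^KT(J_Ke)$ is linear in $\hat e$ and polynomial in $s$. We can therefore solve for the $b_{\nu,i}$ one power of $s$ at a time, so that \eqref{eq:frames} matches the target to any prescribed order.

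Finally, approximate $x+\theta b_{\nu,\gamma}$ by Lemma \ref{near}, to sufficiently high order. The contraction factor is $\theta s^K=\kappa\sigma\ge\sigma^{54}$, so stability holds with an absolute exponent.
\end{proof}

\subsection{Correcting errors that repeat}\label{sec:correct}

\begin{proposition}\label{purify}
Suppose every gate $g$, with $\kappa=\sigma^{50}$, is replaced by $g+e_g$, where $e_g$ is a small real polynomial map of degree at most $3r$. The errors of $g$ and $g^{-1}$ may be unrelated. Then there are a triple $\tilde\bs$, with $\tilde s_m/s_m-1$ small, and a change of variables
\[
h_0(y)=\sigma\,(\id+\zeta)(\tilde\sigma^2y),\qquad \tilde\sigma=\tilde s_0^A,
\]
with $\zeta$ a small polynomial field, such that the following holds. Each ideal gate $g$ with parameters $\tilde\bs$ and $\kappa=\tilde\sigma^{53}$ is, in the coordinates $y$ and on bounded sets, $\approx$ a word $w_g$ in the perturbed gates.

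The words $w_g$ do not depend on the errors. They are stable where the input and output of $g$ are both $O(1/\sigma)$ in the coordinates $y$.
\end{proposition}

\begin{proof}
\emph{Step 1: inverses.} Take the words $\psi_i$ of Lemma \ref{frames} for $T=-\mathrm{Id}$, with $r$ in place of $K$. Let $w_0$ be the concatenation of the loops $\psi_i^{-1}\psi_i$, and let $e_0$ be its error. Let $w$ be any loop stable on bounded sets, with error $e$. Follow $w$ by all the loops $\psi_i^{-1}ww_0\psi_i$. The total error is
\[
e+e_0+\sum_i\psi_i^*(e+e_0)\approx(1-J_r)(e+e_0),
\]
which is negligible for $|x|=O(\sigma)$. Take $w=g^{-1}g$, where $g$ is a stable word. What follows $g$ in this long loop is then a left inverse of the perturbed $g$ for $|x|=O(\sigma)$, up to negligible terms.

Pass to the coordinates $x/\sigma$. The gates $E$ and $\Lambda$ keep their form, and $Y$ now has $\kappa=\sigma^{51}$. For the new translations, use the commutators of $\Lambda_{j,0}^{-A}E_{ij}\Lambda_{j,0}^A$ with the old $\tau_j$ and $\tau_j'$. Construct inverses, as above, for all these words and for the old $Q$. The new $Q_{ijm}$ is then $\Lambda_{i,0}^{-A}Q_{ijm}\Lambda_{i,0}^A$.

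We now have, on bounded sets, each listed gate in the form $g\circ(\id+e_g)$, together with its true inverse, up to negligible terms. The new $e_g$ are small polynomials whose degree is bounded in terms of $r$ alone. Lemma \ref{frames} yields the following principle.
\begin{quote}
$(*)$ Suppose finitely many loops have polynomial errors $R_1\mathbf e,R_2\mathbf e,\dots$, where the $R_i$ are rational linear functions of a tuple $\mathbf e$ of polynomial fields. If a rational linear function $T$ vanishes on $\bigcap\ker R_i$, then some word is $\approx\id+T\mathbf e$.
\end{quote}
Indeed, write $T=\sum T_iR_i$ and apply the lemma to each $T_i$. All degrees arising below are bounded in terms of $r$ and $d$. We choose $K$ larger than all of them, and $A>K$.

\emph{Step 2: the gates $\tau,E,Q$.} Let $\mathbf e$ be the tuple of their errors, and consider all loops in these gates. The errors of finitely many loops already have the same common kernel. On this kernel, $g\mapsto e_g$ extends to the generated group, with $e_{gg'}=g'^*e_g+e_{g'}$. We claim that it is a coboundary: $e_g=g^*\zeta-\zeta$ for a polynomial field $\zeta$.

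Put $\Delta_i=\tau_i^*-1$. The translations commute, so $\Delta_ie_{\tau_j}=\Delta_je_{\tau_i}$. By summation, $e_{\tau_i}=\Delta_i\zeta$ for some polynomial $\zeta$. Subtracting this coboundary, we may assume that $e$ vanishes on translations.

Each $g\in SL_d(\mathbb Z)$ normalizes the translations, so $e_g$ is periodic, hence constant. Commutation with $-I$ gives $2e_g=e_{-I}-g^*e_{-I}$. After subtracting the coboundary of a constant, $e$ vanishes on $SL_d(\mathbb Z)\ltimes\mathbb Z^d$.

Since $Q\tau_iQ^{-1}$ lies in this group, $e_Q$ is constant too. Each coordinate is reversed by some element of $\Sigma$ commuting with $Q$, so $e_Q=0$. This proves the claim.

Let $\pi$ be a rational projection onto the kernel. By $(*)$ we can correct the gates so that their errors become $\pi\mathbf e$. This is the coboundary of a field $\zeta$ depending linearly on $\mathbf e$. After the change of variables $\id+\zeta$, the corrected $\tau,E,Q$ are exact up to negligible terms.

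\emph{Step 3: the other gates.} Suppose $g$ has error $e$, and commutes with finitely many rational polynomial maps $\gamma$ for which we already have exact words. The commutators have errors $\gamma^*e-e$. By $(*)$, we can correct $g$ so that its error is invariant under all these $\gamma$. We use this three times. Other choices of coordinates follow by conjugating with signed permutations.

For $\tau_1'$, use all translations and the elements of $\Sigma$ fixing $x_1$. The invariant fields are multiples of $\partial_1$. We obtain translation by some $\alpha=1/N+{}$small. Lemma \ref{shear}, with $\alpha$ in place of $1/N$, gives translation by
\[
2\alpha-N\alpha^2=1/N-N(\alpha-1/N)^2\approx1/N .
\]

Recall that a matrix $\mathrm{diag}(u,u^{-1})$ is a product of shears with entries $u$, $-u^{-1}$ and $\pm1$. Taking $N_0$ even, we therefore have the maps $(x_1,x_j)\mapsto(2x_1,x_j/2)$. For $\Lambda_{1,m}$, use these maps and $\tau_j$, for all $j\ge2$. The invariant fields are multiples of $x_1\partial_1$. We obtain an exact lever with some ratio $\tilde s_m$.

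Regard $Y_{12}$ as a perturbation of the gate with $\kappa=\tilde\sigma^{51}$. Use the same maps for $j\ge3$, and also $E_{32}$. The invariant fields have the form $p(x_2)x_1\partial_1$. Define $Y_{32}$ by conjugation. The ideal $Y_{12}Y_{32}^{-1}$ acts on $(x_1,x_3)$ as $\mathrm{diag}(u,u^{-1})$ with $u=e^{\kappa x_2}$. Truncating the exponential shows that it is $\approx$ a product of exact shears. Comparison with this product gives a loop with error $p(x_2)(x_1\partial_1-x_3\partial_3)$. So $(*)$ removes the remaining error.

\emph{Step 4: rescaling.} Divide the coordinates by $\tilde\sigma^2$. Translations at the new scale come from Lemma \ref{shear}. The new $Q_{ijm}$ is $\Lambda_{i,0}^{-2A}Q_{ijm}\Lambda_{i,0}^{2A}$, and $\kappa$ becomes $\tilde\sigma^{53}$. On inputs of size $O(1/\sigma)$, these words stay in bounded sets of the previous coordinates. This gives the last assertion. For every gate other than an expanding lever, it holds on all inputs of that size.
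\end{proof}

\subsection{The machine}

Let $d=2k+l$, where $k$ is even and $l$ is a large even absolute constant. Write points as $(a,b,z)\in\R^k\times\R^k\times\R^l$, and define the involutions
\[
S(a,b,z)=(b,a,z),\qquad Z(a,b,z)=(\sigma^{-5}b,\ \sigma^5a,\ z).
\]
An \emph{address} is a vector $c\in\{0,\dots,q\}^k$, identified with $(c,0,0)$. Its first three digits are its \emph{mode}, \emph{type} and \emph{flag}. The other digits form its \emph{serial number}.

The machine is defined on finitely many boxes, called \emph{cells}, centered at addresses. It has the form
\[
F_{\bs}=Z\circ G_{\bs},\qquad G_{\bs}(c+x)=c'+u_c(x).
\]
There are three kinds of cells.

\paragraph{Program cells.} Their addresses $c_1,\dots,c_\ell$ have mode $8$, flag $0$ and distinct serial numbers. We put $c_j'=c_{j+1}$, cyclically. The type of a cell determines its radius and its instruction $u$:
\[
\begin{array}{lll}
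\text{a gate } g \text{ with }\kappa=\sigma^{50}: & u(x)=\sigma^{10}g(\sigma^{-10}x), & \text{radius }\sigma^9;\\
\text{``up''}: & u=\sigma^{-8}S, & \text{radius }\sigma^{12};\\
\text{``down''}: & u=\sigma^{8}S, & \text{radius }\sigma^{4}.
\end{array}
\]
The program will be specified later. Let $c_{\rm ret}$ be the address with mode $8$, type ``down'', and all other digits zero.

\paragraph{Table cells.} Every address of mode at most $7$ has a cell, with radii $(\sigma^4,\sigma^4,\sigma^5)$ in $(a,b,z)$.
\begin{itemize}
\item In mode $0$, $G_{\bs}$ is the identity.
\item In mode $1$, $u_c=\id$ and $c'=\iota(c)$. The involution $\iota$ ignores the mode. It exchanges $c_j$, with its flag raised to $1$, with $c_{j+1}$, and it fixes all other addresses.
\item In mode $2m+2$, for $m=0,1,2$, the map $u_c$ multiplies $z_1$ by $s_m$, and $c'$ is $c$ with mode $2m+3$. Mode $2m+3$ does the inverse.
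\end{itemize}
The \emph{lookup} $L$ is the involution given by the same formula $c+x\mapsto c'+u_c(x)$. We use it where $x$ and $u_c(x)$ have size $(O(\sigma^5),O(1),O(\sigma))$.

\paragraph{Computing cells.} Fix four addresses $c_{\rm loop},c_{\rm send},c_{\rm exit},c_{\rm in}$ of mode $9$ and distinct types. The last one has no cell. The cell Exit has the radii of a table cell, and $u=\id$.

In the cells Loop and Send, some $z$-coordinates are \emph{registers}. A value $w$ is stored there as $\sigma^{500}w$. The registers are:
\begin{itemize}
\item one bit for each state of the counter machine, with $w_h$ for the halting state;
\item two counters, which store $n$ as $16^{-n}$, and two test bits;
\item timer registers $t,t',\xi,v_0,v_1,v_2$.
\end{itemize}
Both cells allow register values up to $\sigma^{-100}$ in modulus, except that $|\xi|,|w_h|\le2$ in Loop. Their other radii are those of a table cell.

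Let $\varphi(w)=3w^2-2w^3$. The polynomial map $P_{\rm loop}$ applies $\varphi$ to every state bit and test bit, and sends $(t,t',\xi)$ to $(t^2,t'^2,v_0t)$. It fixes the other registers.

The polynomial map $P_{\rm send}$ performs one step of the counter machine. The new state bits, and the factors in $\{16,1,1/16\}$ that multiply the counters, are multilinear functions of the bits. It also copies the new counters into the test bits, sends $(v_0,v_1,v_2)$ to $(v_1,v_2,t')$, and resets $(t,t',\xi)$ to $(4,\frac12,0)$. Both maps have degree at most $4$.

With $\sigma_1=s_1^A$, the desired outputs in $a$, $b$ and the registers are
\begin{align*}
\text{Loop:}&\quad\bigl(0,\ \ \sigma^5[c_{\rm loop}+\xi(c_{\rm send}-c_{\rm loop})+\xi w_h(c_{\rm exit}-c_{\rm send})],\ \ \sigma^{500}P_{\rm loop}(w)\bigr),\\
\text{Send:}&\quad\bigl(\sigma_1^5c_{\rm loop},\ \ \sigma^5c_{\rm ret}+\sigma^{10}c_{\rm in},\ \ \sigma^5\sigma_1^{500}P_{\rm send}(w)\bigr).
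\end{align*}
We realize them, up to $O(\sigma^{2000})$, by an automorphism $u_c$ in four stages. Multiply all non-register coordinates by $\sigma^{2000}$. Add the three outputs to $a$, $b$ and a set of scratch $z$-coordinates. Multiply the registers by $\sigma^{2000}$. Finally, send (registers, scratch) to (scratch, $-$registers).

\medskip
In every cell, $u_c$ is injective and preserves orientation. It is holomorphic and $O(\sigma^4)$ on any fixed complex dilation of the cell. The map $c\mapsto c'$ is injective. So $F_{\bs}$ is an orientation-preserving embedding of the union of the cells.

Here is how instructions are executed. If $u(x)=O(\sigma^{10})$, then $F_{\bs}(c_j+x)$ lies in the table cell with address $0$. Therefore
\[
F_{\bs}^2(c_j+x)=c_{j+1}+u(x).
\]
If $c_j$ is ``up'', $c_{j+1}$ is ``down'', and $x=\sigma^{13}(a,b,z)$, then
\begin{equation}\label{eq:up}
F_{\bs}(c_j+x)=(a,\ \sigma^5c_{j+1}+\sigma^{10}b,\ \sigma^5z).
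\end{equation}
For $(a,b,z)$ in the domain of $L$ this point lies in a table cell, and $F_{\bs}^4(c_j+x)=c_{j+2}+\sigma^{13}L(a,b,z)$.

\paragraph{Good perturbations.} Let $\|\cdot\|$ denote the $C^r$ norm of a function on a cell, after the cell has been rescaled to $[-1,1]^d$. A function of an address is \emph{local} if, for each value of the first three digits, it is a sum of functions of at most $r$ serial digits each.

A $C^r$ map $f$, defined on all cells except Exit, is \emph{$\bs$-good} if $e=Z^{-1}f-G_{\bs}$ satisfies two conditions.
\begin{enumerate}
\item[(G1)] $\|e\|\le\sigma^r$ on every cell.
\item[(G2)] On program cells,
\[
e(c_j+x)=\alpha_{c_j}(x)+\beta_{c_{j+1}}(u(x))+\eta_j(x),\qquad\|\eta_j\|\le\sigma^{1.4r}.
\]
Here $\alpha_c$ is holomorphic on the complex cell of doubled radius, and $\beta_c$ on the polydisc of radius $2\sigma^4$. Both are real on real points, bounded by $\sigma^r$, and local in $c$.
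\end{enumerate}
The \emph{truncation} $\bar f$ is obtained by replacing each $\eta_j$, and $e$ on each table cell, by its Taylor polynomial of degree less than $r$ at the center.

\subsection{Running a word on the machine}\label{sec:run}

A \emph{letter} is a gate, acting on $x/\sigma^{10}$, or the lookup $L$, acting on $x/\sigma^{13}$. Choose primes $k\le q_1<q_2<2q_1$, and put $q=q_1+q_2$.

\begin{lemma}\label{run}
Let $W$ be a word of at most $q_1^{k-3-r}/(2q^r)$ letters, beginning with a gate and stable on $\Omega$. There is a program with the following property. For every good $f$, up to negligible terms and a conjugation by $h_1=\id+{}$small, the map $\bar f^{2\ell}$ acts on $c_1+\Omega$ as $W$ with each letter $g$ perturbed by two errors.
\begin{enumerate}
\item[(i)] A small error that depends only on $g$. It is a polynomial of degree at most $3r$. For $L$ there is one such polynomial for each table address.
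\item[(ii)] A holomorphic \emph{residual error} of size $O(\sigma^{1.4r-C})$, which depends on the position in $W$. For $L$ it consists of two polynomials of degree less than $r$, added before and after $L$, which do not depend on the table address.
\end{enumerate}
The orbit stays within $O(\sigma)$ of the center of each visited cell, in rescaled coordinates.
\end{lemma}

\begin{proof}
Choose positive integers $n_1,n_2\le q^r$ with $n_1q_1^r=n_2q_2^r+1$. Replace each letter $g$ by the block
\[
g,\ g^{-1},\ g,\ \dots,\ g^{-1},\ g,
\]
with $n_1q_1^r$ odd positions and $n_2q_2^r$ even positions. Each lookup becomes two instructions, ``up'' and ``down''.

Identify $\mathbb F_{q_1}$ with the digits below $q_1$, and $\mathbb F_{q_2}$ with the next $q_2$ digits. Over each field, take a Reed--Solomon code of length $k-3$ and dimension $r$. Every coset of this code projects bijectively onto any $r$ coordinates. So, for a fixed type, a local function has the same sum over all cosets.

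Give the odd positions of a block the serial numbers in $n_1$ unused cosets over $\mathbb F_{q_1}$. Give the even positions those in $n_2$ unused cosets over $\mathbb F_{q_2}$. For lookups, do this separately for ``up'' and ``down''. By the length assumption there are enough cosets.

The formulas for executing instructions show that the resulting word is stable. Comparing them with the radii of the cells gives the last assertion. We now expand to first order by Lemma \ref{first}.

Charge three errors to the instruction at $c$. They are $\beta_c$, the error of the table cell visited just before $c$, and $\alpha_c$. The table error is a polynomial of degree less than $r$ evaluated at $Z(c+x)$, so it is local in $c$. The other two are local by (G2). For $c_1$, the first two errors occur at the end of the cycle instead of the beginning. Moving them is the conjugation $h_1$.

Within a block, the ideal maps before and after an odd position are the same for all odd positions. Hence the errors charged to these positions enter only through their sum, which does not depend on the cosets used. The same holds for even positions. The total error of the block therefore depends only on $g$.

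The functions $\alpha_c,\beta_c$ are used only on a fraction $O(\sigma)$ of their radius. They may thus be replaced by Taylor polynomials of degree less than $r$. Composing with a gate, and truncating exponentials, gives degree at most $3r$. This proves (i). The polynomials coming from the $\eta_j$ give (ii).
\end{proof}

\subsection{The machine simulates itself}\label{sec:self}

We now work in the coordinates $y$ of Proposition \ref{purify}, and ignore the residual errors. We have exact gates with parameters $\tilde\bs$, up to negligible terms. We also have a perturbed lookup $\tilde L$. Near each table address its error is $\approx$ a small polynomial of degree less than $K$. Put
\[
\bs^+=(\tilde s_1,\ \tilde s_2,\ \tilde s_0^2),\qquad\sigma_+=\tilde s_1^A,\qquad\rho=\sigma_+^4=O(\sigma^5).
\]
We construct a word $\cW$ that simulates $F_{\bs^+}$. It handles points $\delta+x$, where $\delta$ is a vector of \emph{digits} in $\{0,\dots,q\}$ and $x=O(\rho)$ is the \emph{fine part}. Between the operations below, the $z$-coordinates hold no digits. For the two further coordinates in Lemma \ref{shear} we always take $z$-coordinates that hold no digits.

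\paragraph{Digit operations.} Let $\Phi$ be an iterate of $\varphi$ that is flat to order $r$ at $0$ and $1$. The polynomial
\[
\chi_j(t)=\Phi\Bigl(\prod_{0\le i\le q,\ i\ne j}\frac{t-i}{j-i}\Bigr)
\]
is the indicator of the digit $j$, up to a negligible error $O(\rho^r)$. The denominator divides $q!$, and hence $N$.

By Lemma \ref{shear}, we can add to a coordinate, or subtract from it, any digit-valued function of two other digits. In particular we can move a digit to a coordinate that holds none: add it there, then subtract the copy from the original. In the same way we can permute the values of a digit. Fine parts are unchanged.

\paragraph{Fine gates.} To apply a gate to $x/\rho$, move the digits of its coordinates to unused $z$-coordinates. Expand its coordinates by $1/\rho$, apply the gate, contract them again, and move the digits back. This word is stable. Thus Lemma \ref{frames} and principle $(*)$ are available for fine parts.

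\paragraph{Controlled shears.} A \emph{class} is a value of the pair (mode, type). Let $\chi$ be its polynomial indicator. Inserting the factor $\chi$ into a fine shear makes the shear act on that class only.

The coefficient of the shear may have a denominator that is a monomial in $\tilde\bs$ of size at least $\sigma^C$. To achieve this, contract the target coordinate by that monomial before the shear, and expand it afterwards. The word is stable provided the resulting fine parts are $O(\rho)$.

The commutator of $Y_{im}$ with $x_m\add\chi\lambda x_j$ multiplies $x_i$ by $\exp(\tilde\sigma^{53}\chi\lambda x_j)$. So we also have controlled fine gates $Y$ with $\kappa=\sigma_+^{44}$, because $\lambda=\sigma_+^{44}/\tilde\sigma^{53}\le1$.

\paragraph{Exact lookups.} Suppose the mode of $\delta$ is $0$, $1$, $2$, $4$ or $6$, so that $u=u_\delta$ is the identity or a contracting lever. For bounded $x$, write
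\[
\tilde L(\delta+\rho x)\approx\delta'+\rho\,u(x+e(x)),\qquad
\tilde L(\delta'+\rho\,ux)\approx\delta+\rho(x+\bar e(x)).
\]
The fields $e,\bar e$ are small polynomials of degree less than $K$, depending on $\delta$.

Let $g$ be $\id$, $-I$ or some $\tau_i$, acting on fine parts. The map $\bar g=ugu^{-1}$ is available at $\delta'$, as a fine word controlled by the mode. The loop $\tilde L\,\bar g^{-1}\tilde L\,g$ has error $g^*e+\bar e$. No nonzero polynomial field is invariant under $-I$ and all the $\tau_i$. So these loop errors determine $e$ and $\bar e$.

By $(*)$, there are words $U,\bar U$, independent of $\delta$, acting on fine parts as $\id-e$ and $\id-\bar e$. Then $\tilde LU\approx L$ near $\delta$, and $\bar U\tilde L\approx L$ on the image near $\delta'$.

\paragraph{Controlled levers and the jump.} Move the mode digit to $b_1$. Write into $a_1$ a lever mode on a given class, and $0$ on the other classes. Perform an exact lookup, erase $a_1$, and move the mode back. This applies a lever or its inverse to $z_1$, on that class only. Conjugating by fine signed permutations gives levers on any fine coordinate.

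The \emph{jump} is the same procedure, except that we write $1$ into $a_1$ if the mode is $1$ or $8$, and $0$ otherwise. It applies $\iota$ to the addresses of modes $1$ and $8$.

\paragraph{The word $\cW$.} It has five stages.
\begin{enumerate}
\item Expand all coordinates by $\sigma_+^{-5}$.
\item Apply the maps $u_c$ of $F_{\bs^+}$ to the fine parts, one class at a time. Then raise the flag in mode $8$, and exchange the modes $2m+2$ and $2m+3$.
\item Perform the jump.
\item Apply $SUS$. Add $c_{\rm exit}$ to $b$ on the class of $c_{\rm exit}$. Apply $S\tilde LS$; we call this lookup the \emph{port}. Subtract $c_{\rm send}$ from $b$ on the class of $c_{\rm in}$.
\item Apply $(a,b,z)\mapsto(b,\ \sigma_+^{10}a,\ \sigma_+^5z)$.
\end{enumerate}
Stage 2 is possible because each $u_c$ is composed of the shears and levers above, or is a gate $Y$. In the unit $\rho$, that gate has $\kappa=\sigma_+^{50-6}$. The fine parts stay $O(\rho)$ throughout, and the total expansion or contraction of any coordinate is at most $\sigma^{-C}$. So $\cW$ is stable.

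Stages 2 and 3 compute $G_{\bs^+}$. On every cell except Exit, the two additions in stage 4 do nothing, and the port is a lookup at address $0$. Stage 4 is then $S\tilde LUS\approx\id$. Therefore
\begin{equation}\label{eq:sim}
\cW(\sigma_+^5y)\approx\sigma_+^5F_{\bs^+}(y)
\end{equation}
on any fixed complex dilation of these cells.

\paragraph{Closing the construction.} Let $W$ be $\cW$ with every gate $g$ replaced by the word $w_g$ of Proposition \ref{purify}. As a sequence of letters, $W$ does not depend on $\bs$ or $f$. It does not depend on the program either, since it reads $\iota$ from the table.

Each formula to which we applied Lemma \ref{shear} has depth at most $C\log q+C'$, where $C'$ is independent of $q$. This includes formulas for the integer $q!$ and for the binomial coefficients $\binom qj$. The number of types is also independent of $q$. As the depth of substitution is absolute, $W$ has at most $C''q^C$ letters, with $C''$ independent of $q$.

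Choose $k>2r+C+4$. Then Lemma \ref{run} applies to $W$ for large $q$, and this defines the program. In assigning addresses, we give $c_{\rm ret}$ to the last instruction of the port's block. This is possible because the cosets, and the order within a block, are arbitrary. The machine is now completely specified.

\subsection{The renormalization step}\label{sec:renorm}

\begin{proposition}\label{renorm}
Let $\bs$ be admissible and let $f$ be $\bs$-good. There are a triple $\bs^+=(\tilde s_1,\tilde s_2,\tilde s_0^2)$, with $\tilde s_m/s_m-1$ small, and an analytic embedding $h$ into the cell $c_1$, with the following properties.
\begin{enumerate}
\item[(i)] The map $f^+=h^{-1}f^{2\ell}h$ is $\bs^+$-good. The orbit segments defining it stay in cells other than Exit.
\item[(ii)] If $y$ lies in the Exit cell for $\bs^+$, then the $f$-orbit of $h(y)$ reaches Exit.
\item[(iii)] A point of Send with register values $w$ reaches, through cells other than Exit, a point $h(y)$ with $y$ within $\sigma^{1900}$ of $(c_{\rm loop},\ \sigma_+^5c_{\rm in},\ \sigma_+^{500}P_{\rm send}(w))$.
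\item[(iv)] The objects $\bs^+,h,f^+$ and a decomposition {\rm(G2)} of $f^+$ are computable from $\bs,f$ and a decomposition of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{purify} to the repeating errors of Lemma \ref{run}(i), and put
\[
h(y)=c_1+h_1\bigl(\sigma^{10}h_0(\sigma_+^5y)\bigr).
\]
By \eqref{eq:sim}, the map $h^{-1}\bar f^{2\ell}h$ is $\approx F_{\bs^+}$ plus the first-order effect of the residual errors. That effect is holomorphic and $O(\sigma^{1.4r-C})$. It remains to find its structure, and to pass from $\bar f$ to $f$.

\emph{The residual errors are polynomial.} Consider one occurrence of a gate $g$ in $\cW$, and collect the residual errors inside $w_g$. By Step 4 of Proposition \ref{purify}, their first-order effect is holomorphic and $O(\sigma^{1.4r-C})$ on the polydisc of radius $1/\sigma$. For an expanding lever we view it as a function of the output. On bounded sets it is therefore $\approx$ a polynomial of degree less than $r$. Lemma \ref{run}(ii) gives the same for lookups.

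So the effect is a sum of terms $D\cW_{\rm rest}\cdot p(y_*)$. Here $p$ is a fixed polynomial map of degree less than $r$, the point $y_*$ is an intermediate point of $\cW$, and $\cW_{\rm rest}$ is the part of $\cW$ that follows the error.

\emph{Their effect is local.} Start from a program cell $c+x$ of $F_{\bs^+}$. A digit move treats one digit nonlinearly. Every other operation in Section \ref{sec:self}, apart from lookups, treats the serial digits linearly. Lookups change serial digits only during the jump, where they alternate between those of $c$ and $c'$. Hence, up to negligible terms, each intermediate point has one of the forms
\[
\lambda(c)+\Psi(x;\,c^{(1)},c^{(2)},c^{(3)},c^{(i)})
\qquad\text{or}\qquad
\lambda(c')+\Psi(u(x);\,c'^{(1)},c'^{(2)},c'^{(3)},c'^{(i)}).
\]
Superscripts denote digits. The linear map $\lambda$, the function $\Psi$ and the index $i$ depend only on the position in $\cW$. The second form occurs only after stage 2. There $\Psi$ is defined for all fine parts $O(\rho)$, whatever the type of $c$.

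The rest of the word sends this point to $c'+u(x)$, followed by the fixed linear map of stage 5. By the chain rule, $D\cW_{\rm rest}$ is determined by $Du\,(D\Psi)^{-1}$ in the first case, and by $(D\Psi)^{-1}$ in the second. So it depends on at most one serial digit. Each monomial of $p$ involves at most $r-1$ further serial digits.

The terms of the first form thus sum to a local function $\alpha^+_c(x)$, and those of the second form to a local function $\beta^+_{c'}(u(x))$. Both are holomorphic on the required domains and $O(\sigma^{1.4r-C})$.

\emph{From $\bar f$ to $f$.} Let $R$ be the difference $Z^{-1}(f-\bar f)$ on a visited cell, in its rescaled coordinate $\omega$. Taylor's theorem gives
\[
|D^iR(\omega)|=O(\sigma^r|\omega|^{r-i}),\qquad 0\le i\le r.
\]
Along the $\bar f$-orbit, $\omega$ is a holomorphic function of the initial point, and is $O(\sigma)$ on the doubled complex cell. Hence $\|\omega\|=O(\sigma)$. Each term of the chain rule for $R\circ\omega$ is then $O(\sigma^r\sigma^{r-i}\sigma^i)$, so $\|R\circ\omega\|=O(\sigma^{2r})$.

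Insert these remainders one step at a time as the variables $v_j$ of the holomorphic functions $\Theta_j$ from Lemma \ref{first}. By induction, the $f$-orbit and the $\bar f$-orbit differ negligibly in the norm $\|\cdot\|$, and the bound $\|\omega\|=O(\sigma)$ persists. In particular, no derivatives are lost.

Altogether, the error of $f^+$ is $O(\sigma^{1.4r-C})$, and its part $\eta^+$ is $O(\sigma^{2r-C})$. Since $\sigma_+\ge\frac12\sigma^{1.27}$ and $r\ge10C$, these are at most $\sigma_+^r$ and $\sigma_+^{1.4r}$ respectively. This proves (i).

For (ii) and (iii) it suffices to follow the ideal word, since the true orbit differs from it by a small amount. A point of Exit arrives at the port with $a=c_{\rm exit}+O(\rho)$. By \eqref{eq:up}, the first ``up'' instruction of the port sends it into Exit.

A point of Send is mapped to $c_{\rm ret}+\sigma^5Sy$, where
\[
y=(c_{\rm send}+\sigma_+^5c_{\rm loop},\ c_{\rm in},\ \sigma_+^{500}P_{\rm send}(w))+O(\sigma^{1990}).
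\]
It continues as though the port had returned $y$. The rest of stage 4 exchanges $a$ and $b$ and removes $c_{\rm send}$. Stage 5 then gives (iii).

Finally, $\tilde\bs,h_0,h_1,\alpha^+,\beta^+$ are given by explicit finite formulas in $\bs$, $\alpha$, $\beta$ and Taylor coefficients of $f$ of order less than $r$. This proves (iv).
\end{proof}

\subsection{The computation}\label{sec:compute}

\paragraph{The open set.} Choose a large integer $j_0$ and a rational admissible triple $\bs$ with two properties. First, $2^{j_0}$ is within $1\%$ of $20\log_2(1/\sigma)$. Second, the three ratios
\[
\log s_1/\log s_0,\qquad\log s_2/\log s_1,\qquad 2\log s_0/\log s_2
\]
are within $10^{-3}$ of $2^{1/3}$.

Take a closed ball $B$ far from the cells and their images. Let $F=F_{\bs}$ on all cells except Exit. Let $F$ contract $B$ by the factor $\frac14$ about its center, and map Exit by a homothety into the interior of $B\setminus\frac12B$. This is an orientation-preserving embedding of finitely many disjoint closed discs. By the disc theorem \cite{Pal60}, it extends to a compactly supported diffeomorphism $F$ of $\R^d$. Let $X$ be a rational cube containing its support in its interior.

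Let $\cU$ consist of the maps $f\in C^r(X,X)$ such that:
\begin{itemize}
\item $\|Z^{-1}f-G_{\bs}\|<\sigma^{1.4r}$ on all cells except Exit;
\item $f(\text{Exit})\subset\mathrm{int}\,B$;
\item $f(B)\subset\mathrm{int}\,\frac12B$, and $|Df|<\frac12$ on $B$.
\end{itemize}
This set is open and contains $F$. Each $f\in\cU$ is $\bs$-good, with $\alpha=\beta=0$.

\paragraph{The hierarchy.} Starting from $f_0=f$, apply Proposition \ref{renorm} repeatedly. Each application permutes the three ratios cyclically, up to summable errors that tend to $0$ with the initial $s$. So the triples stay admissible.

We obtain good maps $f_n$, with parameters $\sigma_n$, and charts embedding level $n$ into level $0$. All are computable from $f$. (From here on, the subscript of $\sigma$ denotes the level.) Moreover, $\log(1/\sigma_n)$ is within $1\%$ of $2^{n/3}\log(1/\sigma_0)$. The numbers $v^{(n)}=2^{-2^{j_n}}$, with $j_n=j_0+\lfloor n/3\rfloor$, therefore satisfy
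\[
\sigma_n^{21}\le v^{(n)}\le\sigma_n^{12},\qquad v^{(n+3)}=(v^{(n)})^2 .
\]

\paragraph{One step at each level.} Consider a point of Loop at level $n$ with
\[
(t,t',\xi)=(4,\tfrac12,0),\qquad(v_0,v_1,v_2)=(v^{(n)},v^{(n+1)},v^{(n+2)}).
\]
Suppose its state bits and counters encode a configuration with counters at most $n$, with relative error below $1/20$ in the counters. Suppose its test bits equal its counters. Then each test bit is within $1/10$ of $1$ if the counter is zero, and within $1/10$ of $0$ otherwise.

First ignore the errors of $f_n$. After $i\ge1$ steps in Loop,
\[
t=2^{2^{i+1}},\qquad t'=2^{-2^i},\qquad\xi=v^{(n)}2^{2^i}.
\]
For $i<j_n$ we have $\xi\le\sigma_n^6$, so the next point is again in Loop. For $i=j_n$ we have $\xi=1$.

The map $\varphi$ replaces a distance $\varepsilon\le1/10$ from $\{0,1\}$ by at most $4\varepsilon^2$. So by this time every bit is within $\sigma_n^{12}$ of its correct value. The next point is in Exit if the state is halting, and in Send otherwise. It has $t'=v^{(n+3)}$, and all registers have stayed below $\sigma_n^{-85}$. From Send, Proposition \ref{renorm}(iii) leads to a point of Loop at level $n+1$ of the same form, encoding the next configuration.

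Now include the errors. Each step at level $n$ changes the register values by at most an additional $\sigma_n^{1000}$. So $t,t',\xi$ enter level $n$ with errors at most $\sigma_n^{700}$. The squarings multiply relative errors by $O(2^{j_n})=O(\log(1/\sigma_n))$. Hence $t$ and $t'$ keep relative errors below $\sigma_n^{690}$.

The register $v_0$ was produced three levels earlier, so its relative error is below $\sigma_n^{300}$. These errors do not affect the itinerary, and they do not accumulate, because $t$ and $t'$ are reset at each level.

The bits are restored to accuracy $O(\sigma_n^{12})$ at each level. Since $16^n\le1/\sigma_n$, the counters acquire a relative error $O(\sigma_n^{12})$ at level $n$. The sum of these errors is below $1/20$. So the simulation continues correctly for as long as the counter machine runs.

\begin{proof}[Proof of Theorem A]
In Loop at level $n$, take the point of the above form that encodes the initial configuration with counters $(n,0)$. Take an open box around it, so small that the register values vary by less than $\sigma_n^{1000}$. Let $V_n$ be a rational ball inside the image of this box at level $0$. It is computable from $f$.

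If $n\in H$, every orbit from $V_n$ reaches Exit at some level. By Proposition \ref{renorm}(ii), applied repeatedly, it reaches Exit at level $0$ and then enters $B$. So $V_n\subset W_f$.

If $n\notin H$, every orbit from $V_n$ descends through all the levels. By parts (i) and (iii), it stays forever in the cells of level $0$ other than Exit. It never enters $B$, so $V_n\cap W_f=\emptyset$.
\end{proof}

\section{Proof of Theorem B}

The set $W_f=\bigcup_jf^{-j}(\mathrm{int}\,B)$ is effectively open relative to $f$. Suppose we are given $f$, $\vol(W_f)$ and $n$. Compute $V_n$. Enumerate rational boxes in $W_f$ until their union $W'$ satisfies
\[
\vol(W')>\vol(W_f)-\tfrac12\vol(V_n).
\]
If $n\in H$, then $V_n\subset W_f$, so $W'$ must meet $V_n$. If $n\notin H$, it cannot. This decides $H$.

Next, let $\phi$ be a computable continuous function that equals $1$ on $\frac12B$ and $0$ outside $B$. Along every orbit in $W_f$, it eventually equals $1$. Along every other orbit it is identically $0$. By dominated convergence, every limiting distribution $\mu$ satisfies $\int\phi\,d\mu=\vol(W_f)$. So $\mu$ computes $\vol(W_f)$.

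Finally, compose any $f\in\cU$ with a slight contraction toward the center of $X$. The result maps $X$ into its interior, and can be approximated in $C^r$ by rational polynomial maps. Hence these maps are dense in $\cU$. \qed

\section{Proof of Theorem C}

An oracle for $\omega$ computes $f_\omega$. If it also computes $\vol(W_{f_\omega})$, or a limiting distribution of $f_\omega$, then it computes $H$ by Theorem B. The oracles that compute a fixed non-computable set form a set of Lebesgue measure zero \cite{LMSS56,Sac63}. \qed

\end{document}
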